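# Initial regularity of CR maps: half the known bound suffices, and no bound is independent of the codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Greilhuber and Lamel proved that CR maps into uniformly pseudoconvex hypersurfaces of $\mathbb C^N$ are generically smooth, assuming a condition on their invariant $\nu$ and initial regularity $C^{N-r}$, where $r$ is the Levi rank of the source. We lower the regularity to $C^t$ with $t>(N-r)/2$. For classical domains of types I, II and III we replace their bounds, which are quadratic in the matrix size, by absolute constants. In general no absolute constant works: for every $k$ we construct a proper holomorphic map $\mathbb B^n\to\mathbb B^N$, with $N=O(k^n)$, that is $C^k$ on the closed ball and nowhere smooth on the sphere.

## 1. Introduction

All manifolds are $C^\infty$, and *minimal* means minimal at every point in Tumanov's sense. For non-integer $t$, $C^t$ is the Hölder class. A map is *generically smooth* if it is $C^\infty$ on a dense open set.

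Let $M'=\{\rho=0\}\subset\mathbb C^N$ be *uniformly pseudoconvex*: its Levi form $\mathcal L(\xi,\eta)=\sum\rho_{w_a\bar w_b}\xi_a\bar\eta_b$ is positive semidefinite of constant rank $r'$ on $T^{1,0}M'$. The null bundle $\mathcal N$ of $\mathcal L$ is the holomorphic tangent bundle of the Levi foliation. Greilhuber and Lamel [GL] introduced the tensor
$$R(\bar X,\xi)=\bar X\xi \bmod \mathcal N ,$$
where $\bar X\in T^{0,1}M'$ and the section $\xi$ of $\mathcal N$ is differentiated componentwise. It vanishes for $\bar X\in\bar{\mathcal N}$. Their upper semicontinuous invariant is
$$\nu_w=\max_{0\ne\xi\in\mathcal N_w}\dim\big(\ker R_w(\cdot,\xi)/\bar{\mathcal N}_w\big).$$
We put $\nu_w=0$ if $\mathcal N=0$.

### Previous results

The best general results known to me for such targets are those of [GL], which build on Lamel–Mir [LM].

* **[GL, Theorem 1].** If $\nu\equiv0$ and $M$ is connected and minimal, a CR map $M\to M'$ of class $C^{N-1}$ is generically smooth or has image in one leaf.
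* **[GL, Theorem 2].** If $M$ is a pseudoconvex hypersurface with at least $r$ positive Levi eigenvalues, a CR transversal map $h$ of class $C^{N-r}\cap C^2$ is generically smooth near each $p$ with $\nu_{h(p)}<r$.
* **[GL, Theorem 3]** applies this to classical symmetric domains; see the table below.

Xiao [X] obtains smoothness everywhere for transversal $C^2$ maps when the source is strongly pseudoconvex and the target is 2-nondegenerate of the same Levi rank. For strongly pseudoconvex targets the bound $C^{N-r}$ is due to Berhanu–Xiao [BX].

Forstnerič [F2] proved that proper holomorphic maps $\mathbb B^n\to\mathbb B^N$, $n\geq2$, of class $C^{N-n+1}$ up to the boundary are rational. Here $C^2$ suffices if $N<2n-1$ [H], and $C^3$ suffices if $N\le n(n+1)/2$ [HJX]. It is a long-standing question whether some regularity independent of the codimension suffices. The known irregular examples are only shown to be continuous [Lø, F1, D] or Hölder continuous [S].

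### New results

By Lemma 1 below, a CR map $h:M\to M'$ of class $C^t$, $t>1/2$, has continuous derivatives $Lh$ for $L\in T^{1,0}M$. Let $\mu_h(p)$ be the rank of the form $\mathcal L(Lh,L'h)$ on $T_p^{1,0}M$.

**Theorem A.** *Let $M$ be a minimal CR submanifold, $M'\subset\mathbb C^N$ a uniformly pseudoconvex hypersurface of Levi rank $r'$, and $h:M\to M'$ a CR map of class $C^t$, $t>1/2$. Let $r>\nu\ge0$ be integers with $\mu_h(p)\ge r$ and $\nu_{h(p)}\le\nu$ for all $p$. If*
$$2t>\kappa:=\min\{\,N-r,\ \ 2+(\nu+2)(r'-r)\,\},$$
*then $h$ is generically smooth. If $r=r'$ and $t>1$, then $h$ is smooth everywhere.*

**Corollary.**

1. *[GL, Theorem 1] holds for maps of class $C^t$ with $t>(N-1)/2$.*
2. *[GL, Theorem 2] holds for maps of class $C^t$ with $t>\max\{1,(N-r)/2\}$.*
3. *For $N>n\ge2$, a proper holomorphic map $\mathbb B^n\to\mathbb B^N$ of class $C^t(\overline{\mathbb B^n})$ with $t>(N-n+1)/2$ is rational.*

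**Theorem B.** *Let $M$ be a pseudoconvex hypersurface with at least $r$ positive Levi eigenvalues. A CR transversal $C^t$ map from $M$ into the smooth boundary part of a classical domain is generically smooth in the following cases. In type III it is smooth everywhere.*

| Domain | $r'$ | Range of $r$ (as in [GL]) | Order required in [GL] | New condition |
|---|---|---|---|---|
| $D_I^{m_1,m_2}$, $m_i\ge2$ | $m_1+m_2-2$ | $r\ge r'-1$ | $m_1m_2-r$ | $t>3/2$ |
| $D_{II}^m$, $m\ge4$ | $2m-4$ | $r\ge r'-3$ | $m(m-1)/2-r$ | $t>5$ |
| $D_{III}^m$, $m\ge2$ | $m-1$ | $r=r'$ | $m(m+1)/2-r$ | $t>1$ |
| $D_{IV}^m$, $m\ge3$ | $m-2$ | $r\ge1$ | $m-r$ | $t>(m-r)/2$ |

For small $m$ in type II, Theorem A gives a bound below $5$. The dependence on the dimension in the last row, and in Theorem A, cannot be removed.

**Theorem C.** *For each $n\ge2$ there is a constant $C_n$ with the following property. For all integers $k\ge1$ and $N\ge C_nk^n$ there is a proper holomorphic map $f:\mathbb B^n\to\mathbb B^N$ of class $C^k(\overline{\mathbb B^n})$ that is not rational. Its boundary map is CR transversal and is smooth on no nonempty open subset of the sphere. There is also a CR transversal, nowhere smooth $C^k$ map from the sphere into the smooth boundary part of $D_{IV}^{2N}$, where $\nu\equiv0$.*

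This answers the question above in the negative. For fixed $n$ and large $N$, the regularity threshold for rationality lies between $c_nN^{1/n}$ and $(N-n+1)/2$. I do not determine its exact order. The proof of Theorem C, in Section 5, is independent of Sections 2–4.

## 2. Two analytic lemmas

The statements in this section are local. We may therefore assume that $M\subset\mathbb C^n$ is generic and parametrized by
$$Z(z,s)=(z,\,s+i\varphi(z,s)),\qquad z\in\mathbb C^\ell,\quad s\in\mathbb R^{n-\ell},\quad \varphi(0)=0,\quad d\varphi(0)=0 .$$
The case $\ell=n$ is trivial.

Call smooth sections of $T^{1,0}M\oplus T^{0,1}M$ *horizontal*. Let $\mathcal H^k$ consist of the functions $u$ that are locally uniform limits of smooth functions $u_i$ such that, for all horizontal $X_1,\dots,X_j$ with $0\le j\le k$, the sequence $X_1\cdots X_ju_i$ converges uniformly to a Hölder continuous function. The limit is the distributional derivative $X_1\cdots X_ju$. This class is closed under composition with smooth maps, and the chain and product rules hold in it.

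The first lemma is a version of Stein's principle that holomorphic functions are twice as smooth in complex tangential directions [St]. We derive it from the Baouendi–Treves approximation scheme [BER, §2.4].

**Lemma 1.** *A CR function $u$ of class $C^t$ belongs to $\mathcal H^k$ for every integer $0\le k<2t$.*

*Proof.* After decreasing $t$ slightly, we may assume $t\notin\mathbb Z$.

*Step 1: holomorphic approximation.* Cut off $\varphi$ outside a small neighbourhood of $0$. Then the slices $M_y=M\cap\{\operatorname{Im}z=y\}$ are graphs $\{X+i\phi(X,y):X\in\mathbb R^n\}$, with $\phi(\cdot,y)$ bounded and $|\partial_X\phi|\le1/2$. Let $\chi(X)$ be a cutoff with small support, equal to $1$ near $0$.

Choose a polynomial $p$ such that $E(Z)=p(Z)\exp(-\sum Z_j^2)$ satisfies $\int_{\mathbb R^n}E(X)X^\gamma dX=\delta_{\gamma0}$ for $|\gamma|<t$. This is possible because the Gaussian inner product on polynomials is nondegenerate. Define entire functions
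$$u_\tau^y(Z)=\tau^n\int_{M_y}E(\tau(Z'-Z))\,\chi u\,dZ',\qquad u_\tau=u_\tau^0 .$$
The form $u\,dZ'$ is closed on $M$. By Stokes' theorem, $u^y_\tau-u_\tau$ is therefore an integral over the support of $d\chi$. There $\operatorname{Re}\sum(Z'_j-Z_j)^2$ has a positive lower bound when $Z$ and $y$ are small. Hence $u_\tau^y-u_\tau=O(e^{-c\tau^2})$ near $0$.

Let $q\in M_y$ be near $0$. Since $M_y$ is maximally real, Taylor's formula gives a holomorphic polynomial $P_q$ of degree $<t$ with $|\chi u-P_q|\le C|Z'-q|^t$ on $M_y$. Deforming $M_y$ to $Z+\mathbb R^n$ and using the moment conditions, we get
$$\tau^n\int_{M_y}E(\tau(Z'-Z))P_q(Z')\,dZ'=P_q(Z).$$
For $|Z-q|\le2/\tau$ and $Z'\in M_y$ we have $|E(\tau(Z'-Z))|\le Ce^{-c\tau^2|Z'-q|^2}$. Thus $u_\tau(Z)=P_q(Z)+O(\tau^{-t})$ for such $Z$, uniformly in $q$.

Put $b_i=u_{2^{i+1}}-u_{2^i}$. Near $0$ we then have $u=u_1+\sum_{i\ge0}b_i$ on $M$, and $|b_i|\le C2^{-it}$ within distance $2^{-i}$ of $M$.

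*Step 2: Cauchy estimates.* At $q\in M$ choose unitary affine coordinates $(z',z'')$ centred at $q$, with $T^c_qM=\{z''=0\}$. The set $|z'|\le c2^{-i/2}$, $|z''|\le c2^{-i}$ lies within $2^{-i}$ of $M$. Hence
$$|\partial_{z'}^\alpha\partial_{z''}^\beta b_i(q)|\le C\,2^{i(|\alpha|/2+|\beta|-t)}.$$
A horizontal field $X$ acts on holomorphic functions as $(Xz')\cdot\partial_{z'}+(Xz'')\cdot\partial_{z''}$, and $Xz''(q)=0$. In a nonzero term of $X_1\cdots X_jb_i(q)$, every coefficient $X_az''$ must therefore be differentiated. So only derivatives with $|\alpha|+2|\beta|\le j$ occur. One further arbitrary vector field raises this bound to $j+2$.

Thus $X_1\cdots X_jb_i=O(2^{-i(t-j/2)})$ on $M$, and its gradient is $O(2^i2^{-i(t-j/2)})$. For $j<2t$ the series converges uniformly to a Hölder continuous function. ∎

The second lemma adapts Lamel's almost holomorphic implicit function argument [La] (see also [BX, LM]) to Hölder data.

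**Lemma 2.** *Let $M$ be minimal and $h:M\to\mathbb C^N$ a Hölder continuous CR map. Let $g$ be a vector of Hölder continuous functions, each obtained by applying a smooth differential operator to a continuous CR function. Let $F(w,u)$ be $\mathbb C^N$-valued, smooth in $w$ and a holomorphic polynomial in $u$. If $F(h,\bar g)=0$ near $0$ and the matrix $\partial F/\partial w$ is invertible at $(h(0),\bar g(0))$, then $h$ is smooth near $0$.*

*Proof.* Let $(\zeta,\sigma)$ be the covariables of $(z,s)$. For $v\in\mathbb R^{n-\ell}$ put $D_v=\partial_\varepsilon-iv\cdot\partial_s$. A *$v$-extension* of $u$ is a function $\tilde u(z,s,\varepsilon)$, continuous for small $\varepsilon\ge0$ and $C^1$ for $\varepsilon>0$, with $\tilde u|_{\varepsilon=0}=u$ and $D_v\tilde u=O(\varepsilon^\infty)$. Smooth functions have smooth $v$-extensions by Borel's lemma.

(i) *If $u$ has a $v$-extension, then $WF(u)$ misses $\{\sigma\cdot v<0\}$.* The function $e=\exp(-i\zeta\cdot z-i\sigma\cdot s+\varepsilon\sigma\cdot v)$, where the pairings are real, satisfies $D_ve=0$. For a cutoff $\chi$ with compactly supported $v$-extension $\tilde\chi$, and for $\sigma\cdot v<0$, it follows that
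$$\widehat{\chi u}(\zeta,\sigma)=-\iint_{\varepsilon>0} D_v(\tilde\chi\tilde u)\,e=O(|\sigma\cdot v|^{-\infty}).$$

(ii) *There is $v$ such that $WF(h)$ and $WF(g)$ over $0$ lie in $\{\sigma\cdot v>0\}$.* By Tumanov's theorem [BER, Chapter VIII], the finitely many CR functions involved extend holomorphically to a common wedge, continuously up to the edge. Let $\Gamma$ be its open cone of directions.

For $v\in\Gamma$, a smooth $v$-extension $\tilde Z=Z+i\varepsilon\,v\cdot\partial_sZ+O(\varepsilon^2)$ of $Z$ lies in the wedge near $0$, at distance at least $c\varepsilon$ from its boundary. By Cauchy's estimates, composing the holomorphic extensions with $\tilde Z$ gives $v$-extensions. By (i), each covector in the wave front sets over $0$ satisfies $\sigma\cdot v\ge0$ for all $v\in\Gamma$. The CR equations force $\zeta=0$, so $\sigma\neq0$. Since $\Gamma$ is open, the inequalities are strict. Differential operators do not enlarge wave front sets, so (ii) holds for any $v\in\Gamma$. Fix one.

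(iii) *Each component $u$ of $h$ or $g$ has a $v$-extension with $\tilde u-u=O(\varepsilon^\theta)$ and $\nabla\tilde u=O(1/\varepsilon)$, for some $\theta\in(0,1)$.* Write $\xi=(\zeta,\sigma)$, and cut off $u\in C^\theta$ near $0$. By (ii) there is a symbol $a(\xi)$ of order $0$, supported in $\{\sigma\cdot v\ge c|\xi|,\ |\xi|\ge1\}$, such that $u-a(D)u$ is smooth. Extend $a(D)u$ using the multiplier $a(\xi)e^{-\varepsilon\sigma\cdot v}$.

The Littlewood–Paley piece of $u$ at frequency $2^j$ is $O(2^{-j\theta})$. Localized to that frequency, the multipliers $ae^{-\varepsilon\sigma\cdot v}$ and $a(e^{-\varepsilon\sigma\cdot v}-1)$ have kernels of $L^1$ norm $O(e^{-c'2^j\varepsilon})$ and $O(\min\{1,2^j\varepsilon\})$, respectively. Summing over $j$ proves (iii).

Now take an almost holomorphic extension $\tilde F(w,w^*,u)$ of $F$, polynomial in $u$. Thus $\tilde F(w,\bar w,u)=F(w,u)$ and $\bar\partial\tilde F=O(|w^*-\bar w|^\infty)$. At the base point, the real differential of $\tilde F$ in $w$ is the invertible complex linear map $\partial F/\partial w$. So we can solve $\tilde F=0$ smoothly as $w=\Theta(w^*,u)$. Put
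$$H=\Theta\big(\overline{\tilde h},\overline{\tilde g}\big).$$
Then $H|_{\varepsilon=0}=h$, $\ \overline{\tilde h}-\bar H=O(\varepsilon^\theta)$, and $\nabla H=O(1/\varepsilon)$.

Apply $D_{-v}=\overline{D_v}$ to the identity $\tilde F(H,\overline{\tilde h},\overline{\tilde g})=0$. All terms containing $\bar\partial\tilde F$, $D_{-v}\overline{\tilde h}$ or $D_{-v}\overline{\tilde g}$ are $O(\varepsilon^\infty)$. The remaining term is $\tilde F_wD_{-v}H$, so $D_{-v}H=O(\varepsilon^\infty)$. Thus $H$ is a $(-v)$-extension of $h$. By (i) and (ii), $WF(h)$ is empty over $0$. ∎

## 3. Proof of Theorem A and the Corollary

Let $M$ be minimal, and let $h:M\to M'$ be a CR map in $\mathcal H^k$, $k\ge1$, with $\mu_h(p)>\nu\ge\nu_{h(p)}$ for all $p$. Write $\mathcal N$ also for the pullback of the null bundle. Fix a local frame of $T^{0,1}M$. Below, $\bar L$ denotes a field of this frame and $\bar L^I$ a word in these fields.

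As in [La, LM], we differentiate the covector $\Phi=\rho_w\circ h$. Set
$$A_j(p)=\{\xi\in\mathbb C^N:\ \bar L^I\Phi(p)\cdot\xi=0\ \text{ for all }|I|\le j\},\qquad 0\le j\le k.$$
Then $A_0(p)=T^{1,0}_{h(p)}M'$ and $A_1=\{\xi\in A_0:\mathcal L(\xi,Lh)=0\text{ for all }L\}$. With $d=r'-\mu_h$, this gives
$$\mathcal N\subset A_1,\qquad \dim A_1=N-1-\mu_h,\qquad \dim A_1/\mathcal N=d. \tag{1}$$

Ranks of continuous matrices are locally constant on a dense open set. When proving generic smoothness we may therefore assume that any finitely many such ranks are constant. By Cramer's rule, the kernel of an $\mathcal H^1$ matrix of constant rank has local $\mathcal H^1$ frames.

If $j<k$ and $\xi$ is an $\mathcal H^1$ section of $A_j$, differentiating the equations of $A_j$ shows that
$$\xi(p)\in A_{j+1}(p)\iff \bar L\xi(p)\in A_j(p)\text{ for all }\bar L. \tag{2}$$
If $\xi$ is an $\mathcal H^1$ section of $\mathcal N$, expanding it in a smooth frame of the null bundle of $M'$ gives
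$$\bar L\xi\equiv R(\overline{Lh},\xi)\pmod{\mathcal N}. \tag{3}$$
The vectors $\overline{Lh}(p)$ span a space of dimension $\mu_h(p)>\nu$ modulo $\bar{\mathcal N}$. Let $\Lambda_p$ be a $(\nu+1)$-dimensional subspace of it. By the definition of $\nu$,
$$\xi\mapsto R(\cdot,\xi)|_{\Lambda_p}\ \text{ is injective on }\mathcal N_p. \tag{4}$$

**Proposition 3.**

(a) *If $A_k(p)=0$, then $h$ is smooth near $p$.*

(b) *If all $A_i$ have constant rank and $A_j=A_{j+1}$ for some $j<k$, then $h$ is generically smooth.*

(c) *If all $A_i$ have constant rank and $\dim A_j\le k-j$ for some $j\le k$, then $h$ is generically smooth.*

*Proof.* (a) Since $\bar Lh=0$, the chain rule writes the identity $\bar L^I(\rho\circ h)=0$ as $F_I(h,\bar g)=0$. Here $g$ consists of the derivatives $L^Jh$ with $|J|\le k$, and $F_I$ is polynomial in its second argument. The same formula applied to $\rho_w$ shows that $\partial_wF_I(h,\bar g)=\bar L^I\Phi$. If $A_k(p)=0$, we choose $N$ of these identities with independent gradients and apply Lemma 2.

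(b) Choose a local $\mathcal H^1$ frame $V_i$ of $A_j$ whose matrix contains an identity block of full size. By (2), $\bar LV_i\in A_j$. Its entries in that block vanish, so $\bar LV_i=0$. Thus the $V_i$ are CR, and we may add $V_i$ and $LV_i$ to $g$.

Conjugating $\Phi\cdot V_i=0$ and then differentiating gives the further identities
$$\rho_{\bar w}(h)\cdot\bar V_i=0,\qquad \bar L\big(\rho_{\bar w}(h)\cdot\bar V_i\big)=0 .$$
These have the form required in Lemma 2. Their $w$-gradients are $\Psi_i=\mathcal L(\cdot,V_i)$ and $\bar L\Psi_i$.

Let $U$ be the common kernel of the $\Psi_i$ and the $\bar L^I\Phi$ with $|I|\le j$. Every $\xi\in U$ satisfies $\mathcal L(\xi,\xi)=0$, so $U\subset\mathcal N$ by semidefiniteness. We may assume that $U$ has constant rank.

Suppose $\xi_0$ is annihilated by all our gradients at $p$. Extend it to an $\mathcal H^1$ section $\xi$ of $U$. Differentiating the equations of $U$ gives $\bar L\xi(p)\in U_p\subset\mathcal N_p$ for all $\bar L$. By (3) and (4), $\xi_0=0$. The gradients therefore span, and Lemma 2 applies.

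(c) Either two consecutive terms of $A_j\supset\dots\supset A_k$ agree, or $A_k=0$. ∎

**Proof of Theorem A.** By Lemma 1 we may take $k=\kappa$. If $\kappa=N-r$, then $\dim A_1\le k-1$ by (1), and Proposition 3(c) applies.

For the other bound, suppose $k\ge2$. Extend $\xi_0\in A_2(p)\cap\mathcal N_p$ to a section of $\mathcal N\subset A_1$. By (2) and (3), $R(\cdot,\xi_0)$ maps $\Lambda_p$ into $A_1/\mathcal N$. Hence (4) gives $\dim(A_2\cap\mathcal N)\le(\nu+1)d$, and so
$$\dim A_2\le(\nu+2)d\le(\nu+2)(r'-r).$$
Proposition 3(c) now covers the case $\kappa=2+(\nu+2)(r'-r)$. If $r=r'$ and $t>1$, take $k=2$. Then $A_2=0$ at every point, and Proposition 3(a) applies. ∎

**Proof of the Corollary.** (1) By Theorem A with $r=1$, $h$ is generically smooth on the open set $\{\mu_h\ge1\}$. If this set is not dense, the interior $O$ of $\{\mu_h=0\}$ is nonempty.

On $O$ we have $Lh\in\mathcal N$. So for every local first integral $\pi$ of the Levi foliation, $\pi\circ h$ is constant along horizontal curves. By minimality, $h|_O$ maps locally into plaques.

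Let $p\in\bar O$. In suitable coordinates, the plaques near $h(p)$ are holomorphic graphs $w''=\gamma(w')$ over a fixed polydisc. Take a small connected neighbourhood of $p$. For one of these graphs, the CR map $h''-\gamma(h')$ vanishes on a nonempty open subset of this neighbourhood. By unique continuation for CR functions on minimal manifolds, it vanishes on the whole neighbourhood. Hence $p\in O$. Thus $O=M$, and $h(M)$ lies in one leaf.

(2) Since $r\geq1$, $M$ is minimal. Since $t>1$, $h\in C^1\cap\mathcal H^2$. Differentiating $\Phi\cdot Lh=0$ gives
$$\mathcal L(Lh,L'h)=-\Phi\cdot[\bar L',L]h .$$
The form $\Phi\cdot dh$ annihilates horizontal vectors, and it is nonzero by transversality. So the right side is a nonzero multiple of the Levi form of $M$, and $\mu_h\ge r$. Apply Theorem A near $p$, using the upper semicontinuity of $\nu$.

(3) The boundary map is CR transversal by the Hopf lemma, hence generically smooth by (2). Forstnerič's theorem, stated at the start of Section 5, gives rationality. ∎

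## 4. Proof of Theorem B

By [GL, §6], the invariant $\nu$ equals $r'-2$, $r'-4$, $r'-1$ and $0$ in types I–IV, respectively. As just shown, $\mu_h\ge r$, and $r>\nu$ in each row. Types III and IV follow from Theorem A.

In types I and II, regard matrices as bilinear forms, skew in type II. At a smooth boundary point $Z$, choose unit vectors $x,y$ with $Z(x,y)=1$. The hyperplane $\operatorname{Re}\xi(x,y)=1$ supports the domain. After rescaling, we therefore have $\Phi\cdot\xi=\xi(x,y)$. Locally we may choose $x,y$ as smooth functions of $\Phi$, so that $x,y\in\mathcal H^k$. The description of the leaves in [GL, §6] reads
$$\mathcal N=\{\xi:\ \xi(x,\cdot)=0,\ \xi(\cdot,y)=0\}.$$

Let $H$ be the span of the pairs $(\bar Lx,\bar Ly)$. We take it in $(\mathbb C^{m_1}/\mathbb Cx)\oplus(\mathbb C^{m_2}/\mathbb Cy)$ in type I, and in $(\mathbb C^m/\langle x,y\rangle)^2$ in type II. Then
$$A_1=\{\xi\in A_0:\ \xi(\alpha,y)+\xi(x,\beta)=0\text{ for all }(\alpha,\beta)\in H\},$$
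so $H$ has codimension $d$. Put $U_j=A_j\cap\mathcal N$. By (1), $\dim A_j/U_j\le d$ for $j\ge1$. Differentiating $\Phi$ twice shows that
$$\xi(\alpha,\beta)=0\qquad\text{for }\xi\in U_2,\ (\alpha,\beta)\in H. \tag{5}$$
As before, we assume that all ranks that occur are constant.

**Type I.** Here $k=3$ and $d\le1$. If $U_2=0$, then $\dim A_2\le1$ and Proposition 3(c) applies.

Otherwise, by (5), $H$ is a hyperplane whose equation divides a nonzero polynomial of bidegree $(1,1)$. So that equation involves only $\alpha$ or only $\beta$. By symmetry assume it is $a(\alpha)=0$. The covector $a$ spans the annihilator of $x$ and all $\bar Lx$, and it can be chosen in $\mathcal H^2$.

Every $\xi\in A_1$ now satisfies $\xi(x,\cdot)=0$. Differentiating this and using (2), we see that every $\xi\in A_2$ also satisfies $\xi(\bar Lx,\cdot)=0$. Thus
$$A_2\subset G:=a\otimes(\mathbb C^{m_2})^*\subset A_0 .$$

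* If all $\bar La$ lie in $\mathbb Ca$, then $G$ is stable under every $\bar L$. By (2), $G\subset A_j$ for all $j$, so $A_2=A_3$.
* If some $\bar La\notin\mathbb Ca$, let $a\otimes b$ be a section of $A_2$ whose value at $p$ lies in $A_3$. Then (2) gives $\bar La\otimes b\in G$ at $p$, so $b(p)=0$. Hence $A_3=0$.

Proposition 3 applies in both cases.

**Type II.** Here $k=10$ and $d\le3$. If $\dim U_2\le3$, then $\dim A_2\le6$ and Proposition 3(c) applies. So assume $\dim U_2\ge4$.

If $\xi$ has rank $2j$, the quadratic form $\xi(\alpha,\beta)$ has rank $4j$, and its isotropic subspaces have codimension at least $2j$. By (5), every element of $U_2$ is therefore decomposable. By the classical description of linear subspaces of a Grassmannian, a space of decomposable 2-forms of dimension at least four has a common factor $a$. Thus
$$U_2\subset G:=a\wedge(\mathbb C^m)^*,\qquad a(x)=a(y)=0,$$
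and in particular $G\subset A_0$.

Take independent elements $a\wedge b_1,\dots,a\wedge b_4$ of $U_2$. On $H$ we have $a(\alpha)b_i(\beta)=a(\beta)b_i(\alpha)$. Where $(a(\alpha),a(\beta))\ne0$, these equations define a submanifold of codimension four. Since $d\leq 3$, it follows that $a(\alpha)=a(\beta)=0$ on $H$.

So $a$ annihilates $x$, $y$ and all $\bar Lx,\bar Ly$. A second independent covector with this property would force $d\ge4$. Hence $a$ spans this annihilator and can be chosen in $\mathcal H^{k-1}$. Note also that
$$\dim (A_2+G)/G\le\dim A_2/U_2\le3.$$

* If all $\bar La$ lie in $\mathbb Ca$, then $G\subset A_j$ for all $j$ by (2). Two consecutive terms of $A_2\supset\dots\supset A_6$ must then agree, and Proposition 3(b) applies.
* If some $a'=\bar La\notin\mathbb Ca$, extend an element of $U_3(p)$ to a section $a\wedge b$ of $U_2$. By (2), $a'\wedge b\in A_2+G$ at $p$. The linear map $a\wedge b\mapsto a'\wedge b \bmod G$ is well defined on $G$ and has a one-dimensional kernel. So $\dim U_3\le4$ and $\dim A_3\le7=k-3$. Proposition 3(c) applies. ∎

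## 5. Proof of Theorem C

Let $S=\partial\mathbb B^n$. We use Forstnerič's theorem [F2, Theorem 1.4] in the following form.

> *Let $N>n\ge2$, and let $f:\mathbb B^n\to\mathbb B^N$ be a proper holomorphic map that is $C^{N-n+1}$ up to the boundary near one point of $S$. Then $f$ is rational, of degree at most a constant $D(n,N)$.*

By local regularity of the Poisson integral, the hypothesis holds if $f$ is continuous on $\overline{\mathbb B^n}$ and $f|_S$ is smooth near one point. We shall construct $C^k$ proper maps that vanish to arbitrarily high order at $0$, with $N$ independent of that order.

Adding peak functions in mutually orthogonal directions is the idea of Løw [Lø] and Forstnerič [F1], and the iteration is in the spirit of Nash's embedding scheme. Two further ingredients give high regularity. Each correction is orthogonal to a high-order approximation of the current map. The remaining defect is stored exactly, as a constant plus the squared norm of a Hilbert space valued holomorphic map. Related completions by sums of squares appear in [CD].

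### 5.1. Notation

Fix an integer $m\ge n+1$. **Throughout this section, $C$ and $c$ denote positive constants depending only on $n$.** Maps take values in separable Hilbert spaces. For an integer $\lambda\ge2$, put
$$B_\lambda=\{|z|<1+1/\lambda\},\qquad \|u\|_\lambda=\sup_{B_\lambda}|u|,\qquad \omega(z,x)=1+\lambda|1-\langle z,x\rangle|,$$
where $z\in B_\lambda$ and $x\in S$.

The function $|1-\langle z,x\rangle|^{1/2}$ satisfies the triangle inequality on the closed ball. The cap $\{y\in S:|1-\langle y,x\rangle|<\delta\}$ has measure comparable to $\delta^n$ for $\delta\le2$. Both facts are in [R, §5.1]. Every point of $B_\lambda$ is within $1/\lambda$ of the closed ball. Consequently each of $\omega(z,x)$, $\omega(z,y)$, $\omega(x,y)$ is at most $C$ times the sum of the other two, and hence at most $C$ times their product.

Choose a maximal set $X\subset S$ with $\omega(x,y)>2$ for distinct $x,y\in X$. Partition $S$ into Borel sets $Q_x\subset\{\omega(\cdot,x)\le2\}$, $x\in X$. Comparing volumes gives, for $z\in B_\lambda$ and $R\ge1$,
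$$\#\{x\in X:\omega(z,x)\le R\}\le CR^n,\qquad \sum_{x\in X}\omega(z,x)^{-m}\le C. \tag{6}$$

### 5.2. Four lemmas

**Lemma 4 (partition of unity).** *There are holomorphic maps $\psi_x$ on $B_\lambda$, $x\in X$, vanishing to order at least $\lambda$ at $0$, with*
$$\sum_x|\psi_x|^2=1\text{ on }S,\qquad |\psi_x(z)|\le C^m\omega(z,x)^{-4m}\text{ on }B_\lambda .$$

*Proof.* For $y\in S$ let
$$\phi(z,y)=\langle z,y\rangle^\lambda\big(2+\lambda(1-\langle z,y\rangle)\big)^{-4m}.$$
On $B_\lambda$ the first factor has modulus at most $e$. The bracket has real part at least $1$, and its modulus is comparable to $\omega(z,y)$.

By unitary invariance, $I=\int_S|\phi(z,y)|^2d\sigma(y)$ does not depend on $z\in S$. Integrating over the cap $\omega(z,y)\le2$ gives $I\ge C^{-m}\lambda^{-n}$. Since $\sigma(Q_x)\le C\lambda^{-n}$, the maps $\psi_x(z)=I^{-1/2}\phi(z,\cdot)|_{Q_x}\in L^2(Q_x)$ have the required properties. ∎

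**Lemma 5 (completion).** *If $u$ is holomorphic and $\|u\|_\lambda\le b$, there is a holomorphic map $w$ on $B_\lambda$ with $|u|^2+|w|^2=b^2$ on $S$ and $\|w\|_{2\lambda}^2\le2^{n+1}b^2$.*

*Proof.* Let $\mathcal A$ be the Bergman space of $B_\lambda$, and put $\varrho=1+1/\lambda$. Scale the measure so that the reproducing kernel is
$$K(z,z')=\left(\frac{\varrho^2-1}{\varrho^2-\langle z,z'\rangle}\right)^{n+1}.$$
Then $K(z,z)=1$ on $S$ and $K(z,z)\le2^{n+1}$ on $B_{2\lambda}$.

Write $u=(u_i)$ in an orthonormal basis. The operator $T:\bigoplus_i\mathcal A\to\mathcal A$, $(F_i)\mapsto\sum u_iF_i$, has norm at most $b$. With $K_z=K(\cdot,z)$, its adjoint satisfies $T^*K_z=(\overline{u_i(z)}K_z)_i$.

Let $Q=(b^2-TT^*)^{1/2}$, let $(e_j)$ be an orthonormal basis of $\mathcal A$, and put $w=(Qe_j)_j$. Then
$$|w(z)|^2=\|QK_z\|^2=(b^2-|u(z)|^2)K(z,z).\qquad∎$$

**Lemma 6 (local approximation).** *Let $x\in S$.*

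(a) *For $R\ge2$ and $u$ bounded and holomorphic on $B_\lambda$, there is a linear subspace $W$ of dimension at most $C(n,R)\,m^n$ with*
$$\operatorname{dist}(u(z),W)\le R^{-m}\omega(z,x)^m\|u\|_\lambda\qquad(z\in B_{2\lambda}).$$

(b) *There is a linear operator $T_x$, from holomorphic germs at $x$ to polynomials of degree $<4m$, such that for $2\le\mu\le\lambda$ and $u$ holomorphic on $B_\mu$,*
$$|u(z)-T_xu(z)|\le C^m(\mu/\lambda)^{2m}\omega(z,x)^{2m}\|u\|_\mu\qquad(z\in B_\lambda).$$

*Proof.* Take $x=(1,0)$ and write $z=(z_1,z')$. For $z\in B_\lambda$ and $\delta=\omega(z,x)/\lambda$, we have $|z_1-1|\le\delta$ and $|z'|^2\le3\delta$.

(a) The estimate is automatic where $\omega(z,x)\ge R$, since $0\in W$. Use the coordinates $(\lambda(z_1-1),\sqrt\lambda z')$. In them, the set $\{z\in B_{2\lambda}:\omega(z,x)\le R\}$ is bounded in terms of $R$.

A displacement of length $\epsilon\le1$ from a point of this set changes $|z|^2$ by at most $C\epsilon\sqrt R/\lambda$. So the ball of radius $c/\sqrt R$ about each such point lies in $B_\lambda$. Cover the set by $C(n,R)$ balls of half that radius, centred in the set.

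Let $W$ be spanned by the Taylor coefficients of $u$ of order $<l$ at these centres. By Cauchy's estimates, the distance from $u(z)$ to $W$ on the covered set is at most $2^{1-l}\|u\|_\lambda$. Take $l=1+\lceil m\log_2R\rceil$.

(b) Give $z_1-1$ weight two and $z'$ weight one. Let $T_xu$ be the sum of the Taylor terms of weight $<4m$. The function
$$\tau\mapsto u(1+\tau^2(z_1-1),\tau z')$$
is holomorphic and bounded by $\|u\|_\mu$ for $|\tau|<\varrho:=c(\mu\delta)^{-1/2}$. Hence the part of weight $i$ is at most $\varrho^{-i}\|u\|_\mu$ at $z$.

If $\varrho\ge2$, sum these bounds over $i\ge4m$. If $\varrho<2$, sum them over $i<4m$ and use $|u(z)|\le\|u\|_\mu$. In both cases the error is at most $C^m\varrho^{-4m}\|u\|_\mu$. ∎

**Lemma 7 (cross terms).** *Let $u_x,v_x:B_{2\lambda}\to\mathbb C^N$, $x\in X$, be holomorphic, with*
$$|u_x(z)|\le A\,\omega(z,x)^{-4m},\qquad |v_x(z)|\le A'\omega(z,x)^{2m},$$
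*where $A,A'>0$. Then there are holomorphic maps $u,v$ on $B_{2\lambda}$ with $\langle u,v\rangle=\sum_x\langle u_x,v_x\rangle$ on $S$ and $\|u\|_{2\lambda},\|v\|_{2\lambda}\le C^m\sqrt{AA'}$.*

*Proof.* Multiplying $u_x$ and $v_x$ by reciprocal positive constants, we may assume $A=A'$. Put
$$u=\bigoplus_{x,y\in X}\omega(x,y)^{3m}\,\psi_y\otimes u_x,\qquad v=\bigoplus_{x,y\in X}\omega(x,y)^{-3m}\,\psi_y\otimes v_x .$$
The identity on $S$ follows from Lemma 4. By the product inequalities for $\omega$, the $(x,y)$ components of $u$ and $v$ are bounded respectively by
$$C^mA\,\omega(z,x)^{-m}\omega(z,y)^{-m}\quad\text{and}\quad C^mA\,\omega(x,y)^{-m}\omega(z,y)^{-2m}.$$
Sum first over $x$ and then over $y$, using (6). ∎

### 5.3. The iteration

**Proposition 8.** *There is $C_*=C_*(n)$ such that, for all integers $m\ge n+1$, $N\ge C_*m^n$ and $\lambda_0\ge2$, there is a holomorphic map $f:\mathbb B^n\to\mathbb C^N$ of class $C^{m-1}(\overline{\mathbb B^n})$ with $|f|=1$ on $S$, vanishing to order at least $\lambda_0$ at $0$.*

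*Proof.* Put
$$\lambda_q=4^q\lambda_0,\qquad a_q=4^{-mq},\qquad b_q=2^{-(n+2)/2}a_q,\qquad \gamma_q=\sum_{j>q}b_j^2<1 .$$
We construct holomorphic maps $g_q:B_{\lambda_q}\to\mathbb C^N$, vanishing to order at least $\lambda_q$ at $0$, and Hilbert space valued holomorphic maps $G_q$ on $B_{\lambda_q}$. With $f_q=\sum_{j<q}g_j$, they will satisfy
$$|f_q|^2+|G_q|^2+\gamma_q=1\text{ on }S,\qquad \|G_q\|_{\lambda_q}\le a_q,\qquad \|g_j\|_{\lambda_j}\le C_0^ma_j\quad(j<q). \tag{7}$$
Start with $f_0=0$ and $G_0=\sqrt{1-\gamma_0}$.

Assume (7) at stage $q$. Write $\lambda=\lambda_q$ and $a=a_q$, and take $\omega$, $X$, $\psi_x$ at scale $\lambda$. Abbreviate $\omega_x=\omega(\cdot,x)$. Let $J\ge1$ be an integer, to be chosen in terms of $n$ alone, and put $R=16^J$. The constants $C$ and $C_0$ below do not depend on $J$.

*Step 1: localize the defect.* Let $\Gamma_x=\psi_x\otimes G_q$. Then $\sum|\Gamma_x|^2=|G_q|^2$ on $S$, and $|\Gamma_x|\le C^ma\,\omega_x^{-4m}$.

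Apply Lemma 6(a) to $\Gamma_x$ to get a subspace $W_x$. Let $P_x$ be the orthogonal projection onto it, and put $e_x=(I-P_x)\Gamma_x$. On $B_{2\lambda}$ we have both
$$|e_x|\le C^ma\,\omega_x^{-4m}\quad\text{and}\quad |e_x|\le C^maR^{-m}\omega_x^m.$$
Multiplying these bounds and using (6), we find that $e=\bigoplus_xe_x$ satisfies
$$\|e\|_{2\lambda}\le C^m4^{-mJ}a. \tag{8}$$

*Step 2: approximate the current map.* Split $f_q=f'+f''$, where $f'$ is the sum of the $g_j$ with $j\le q-J$. By Lemma 6(b) and (7),
$$|f'-T_xf'|\le C^ma\,\omega_x^{2m}\sum_{i\ge J}4^{mi}4^{-2mi}\le C^m4^{-mJ}a\,\omega_x^{2m}.$$
Also $\|f''\|_\lambda\le C^m4^{mJ}a$.

Let $W'_x\subset\mathbb C^N$ be spanned by the coefficients of $T_xf'$ and by the subspace that Lemma 6(a) gives for $f''$. Since $R^{-m}=4^{-2mJ}$,
$$\operatorname{dist}(f_q,W'_x)\le C^m4^{-mJ}a\,\omega_x^{2m}\quad\text{on }B_{2\lambda}. \tag{9}$$
Both $W_x$ and $W_x'$ have dimension at most $C(n,J)m^n$. This bound is independent of $N$, $q$ and $\lambda_0$.

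*Step 3: define the correction.* Choose linear isometric embeddings $U_x:W_x\to\mathbb C^N$ one at a time. We require the range of $U_x$ to be orthogonal to $W_x'$, and to the range of each previously chosen $U_y$ with $\omega(x,y)\le R$. By (6), this is possible if
$$N\ge(2+CR^n)\,C(n,J)\,m^n. \tag{10}$$
Put $u_x=U_xP_x\Gamma_x$ and $g_q=\sum_xu_x$. Then $|u_x|\le|\Gamma_x|\le C^ma\,\omega_x^{-4m}$ on $B_\lambda$. Hence $\|g_q\|_\lambda\le C_0^ma$, where $C_0$ depends only on the constants in Lemma 4 and (6). This fixes $C_0$. Also, $g_q$ vanishes to order at least $\lambda$ at $0$.

*Step 4: estimate the error.* Let $\Pi_x$ be the orthogonal projection onto the range of $U_x$, and put
$$v_x=\Pi_x\Big(2f_q+\sum_{y\ne x}u_y\Big).$$
Since $|\Gamma_x|^2=|u_x|^2+|e_x|^2$, expanding $|f_q+g_q|^2$ gives
$$|f_{q+1}|^2=|f_q|^2+|G_q|^2-|e|^2+\operatorname{Re}\sum_x\langle u_x,v_x\rangle\quad\text{on }S. \tag{11}$$

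The range of $\Pi_x$ is orthogonal to $W'_x$, so $|\Pi_xf_q|$ is bounded by (9). For $y\ne x$, we have $\Pi_xu_y=0$ unless $\omega(x,y)>R$. In that case $\omega_y^{-m}\le C^mR^{-m}\omega_x^m$. By (6), these terms contribute at most $C^maR^{-m}\omega_x^m$ in total. Therefore
$$|v_x|\le C^m4^{-mJ}a\,\omega_x^{2m}\quad\text{on }B_{2\lambda}.$$

Lemma 7 gives maps $u,v$ with $\langle u,v\rangle=\sum\langle u_x,v_x\rangle$ on $S$. Together with (8), it yields
$$\|e\|_{2\lambda},\ \|u\|_{2\lambda},\ \|v\|_{2\lambda}\le(C2^{-J})^ma .$$
Now fix $J=J(n)$ so that $C2^{-J}\le\frac14\,2^{-(n+2)/2}$. All three norms are then at most $b_{q+1}$. With this $J$, condition (10) defines $C_*$.

*Step 5: restore the identity.* Apply Lemma 5 at scale $2\lambda$ to $(u+v)/2$. It gives $w$ with
$$|w|^2=b_{q+1}^2-\Big|\frac{u+v}2\Big|^2\text{ on }S,\qquad \|w\|_{4\lambda}^2\le2^{n+1}b_{q+1}^2.$$
Set
$$G_{q+1}=e\oplus\frac{u-v}2\oplus w .$$
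On $S$ we have $|G_{q+1}|^2=|e|^2-\operatorname{Re}\langle u,v\rangle+b_{q+1}^2$. Adding this to (11) and using $\gamma_q=\gamma_{q+1}+b_{q+1}^2$ gives the identity in (7) at stage $q+1$. Moreover,
$$\|G_{q+1}\|_{\lambda_{q+1}}^2\le(2+2^{n+1})b_{q+1}^2\le a_{q+1}^2 .$$
This completes the induction.

By Cauchy's estimates, the derivatives of $g_q$ of order $i$ are $O(\lambda_q^ia_q)=O(4^{-(m-i)q})$ on $\overline{\mathbb B^n}$, with constants independent of $q$. So $f=\sum g_q$ converges in $C^{m-1}(\overline{\mathbb B^n})$. It vanishes to order at least $\lambda_0$ at $0$. Letting $q\to\infty$ in (7) gives $|f|=1$ on $S$. ∎

### 5.4. Conclusion

Take $m=(n+1)k\geq k+1$ and $C_n=\max\{C_*,1\}(n+1)^n$. Given $N\ge C_nk^n$, apply Proposition 8 with $\lambda_0>D(n,N)$.

The resulting map $f$ is of class $C^k(\overline{\mathbb B^n})$. Since $f(0)=0$ and $|f|=1$ on $S$, it is a proper map into $\mathbb B^N$. It is nonzero and vanishes at $0$ to order greater than $D(n,N)$, so it is not rational of degree at most $D(n,N)$. By Forstnerič's theorem, $f|_S$ is nowhere smooth. In particular $f$ is not rational. The Hopf lemma, applied to $|f|^2-1$, gives CR transversality.

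Finally, recall that
$$D_{IV}^{2N}=\{z:\ z^*z<1,\ 1+|z^Tz|^2-2z^*z>0\}.$$
The map $h=\frac12(f,if)$ satisfies $h^Th=0$ and $h^*h=|f|^2/2$, so the defining function pulls back to $1-|f|^2$. Thus $h|_S$ is a CR transversal, nowhere smooth $C^k$ map into the smooth boundary part. ∎

## References

[BER] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Real Submanifolds in Complex Space and Their Mappings*, Princeton University Press, 1999.

[BX] S. Berhanu, M. Xiao, On the $C^\infty$ version of the reflection principle for mappings between CR manifolds, *Amer. J. Math.* 137 (2015); arXiv:1411.2037.

[CD] D. Catlin, J. P. D'Angelo, A stabilization theorem for Hermitian forms and applications to holomorphic mappings, *Math. Res. Lett.* 3 (1996).

[D] A. Dor, Proper holomorphic maps between balls in one co-dimension, *Ark. Mat.* 28 (1990).

[F1] F. Forstnerič, Embedding strictly pseudoconvex domains into balls, *Trans. Amer. Math. Soc.* 295 (1986).

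[F2] F. Forstnerič, Extending proper holomorphic mappings of positive codimension, *Invent. Math.* 95 (1989).

[GL] J. Greilhuber, B. Lamel, Regularity of CR maps into uniformly pseudoconvex hypersurfaces and applications to proper holomorphic maps, *Ann. Sc. Norm. Super. Pisa Cl. Sci.* 24 (2023), 1949–1980; arXiv:2302.14016. Numbering follows the arXiv version.

[H] X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, *J. Differential Geom.* 51 (1999).

[HJX] X. Huang, S. Ji, D. Xu, Several results for holomorphic mappings from $\mathbb B^n$ into $\mathbb B^N$, *Contemp. Math.* 368 (2005).

[La] B. Lamel, A $C^\infty$-regularity theorem for nondegenerate CR mappings, *Monatsh. Math.* 142 (2004).

[LM] B. Lamel, N. Mir, On the $C^\infty$ regularity of CR mappings of positive codimension, *Adv. Math.* 335 (2018).

[Lø] E. Løw, Embeddings and proper holomorphic maps of strictly pseudoconvex domains into polydiscs and balls, *Math. Z.* 190 (1985).

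[R] W. Rudin, *Function Theory in the Unit Ball of $\mathbb C^n$*, Springer, 1980.

[S] B. Stensønes, Proper maps which are Lipschitz $\alpha$ up to the boundary, *J. Geom. Anal.* 6 (1996).

[St] E. M. Stein, Singular integrals and estimates for the Cauchy–Riemann equations, *Bull. Amer. Math. Soc.* 79 (1973).

[X] M. Xiao, Regularity of mappings into classical domains, *Math. Ann.* 378 (2020).
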